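# Adaptive Confidence Regions for the Minimizer of a Multivariate Convex Function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the minimizer and the minimum of a convex function of $d$ variables admit honest confidence sets that are optimal at every individual function, up to a factor depending only on $d$. This settles the multivariate form of a problem that Cai, Chen and Zhu (2024) solved on the line. The method is to cover a surrogate $f^\star$, obtained by flattening the part of the bottom of $f$ that the data cannot resolve. One finite-sample procedure attains the optimal volume, the optimal width in every direction and the optimal interval length, with no logarithmic loss. We treat white noise and random design regression.

## 1. Introduction

### 1.1. Motivation

Let $Y$ be observed in the white noise model
$$
dY(x)=f(x)\,dx+\varepsilon\,dW(x),\qquad x\in\Omega, \tag{1}
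$$
where $\Omega\subset\mathbb R^d$ is a convex body and $f$ belongs to the class $\mathcal F$ of continuous convex functions on $\Omega$. Write $M(f)$ for the minimum of $f$ and $Z(f)$ for its set of minimizers. We want a confidence region $B$ for $Z(f)$ and a confidence interval $I$ for $M(f)$. Call them *honest* if
$$
\mathsf P_f\{Z(f)\subset B\}\ge1-\alpha,\qquad \mathsf P_f\{M(f)\in I\}\ge 1-\alpha
$$
for every $f\in\mathcal F$ with a unique minimizer.

Worst-case size says little here. A flat function has a minimizer that cannot be located, and a steep one has a minimum that cannot be estimated. The natural targets are therefore local:
$$
V^*(f)=\inf_B \mathsf E_f|B|,\qquad W^*(f)=\inf_B\mathsf E_f\operatorname{diam}(B),\qquad L^*(f)=\inf_I\mathsf E_f|I|. \tag{2}
$$
The infima run over honest procedures, and the diameter is taken in any seminorm. Each infimum may use a procedure tailored to $f$ and to the seminorm. The question is whether a single procedure comes within a constant factor of all of them.

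Cai, Chen and Zhu (2024) showed that it does when $d=1$, and named the multivariate case as a problem for further work. Three difficulties appear when $d\ge2$:

1. There is no interval to bisect.
2. The set on which $f$ is nearly minimal can be a thin valley of unknown shape and orientation.
3. A search over locations and shapes ordinarily costs a logarithmic factor.

### 1.2. Surrogates

Genovese and Wasserman (2008) traced the failure of adaptive confidence bands to *spoilers*: functions close to a simple model in $L^2$ but far from it in the loss of interest. Their remedy is to cover a simpler surrogate that keeps the detectable features of $f$. Their procedure tests a sequence of models and reports the first one that fits.

Our approach to minimization resembles theirs, and we borrow their terms. Put
$$
K_f(t)=\{x\in\Omega: f(x)\le M(f)+t\}.
$$
Let $u=\varepsilon z_\alpha$, where $z_\alpha$ is the upper $\alpha$-quantile of the standard Normal, and let $t_f$ solve
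$$
t_f^2\,|K_f(t_f)|=u^2. \tag{3}
$$

**Definition.** The *surrogate* of $f$ is $f^\star=\max\{f,\,M(f)+t_f\}$. The *basin* of $f$ is $K_f=K_f(t_f)=Z(f^\star)$.

Since $\|f^\star-f\|_2\le u$, the data cannot reliably tell $f$ from $f^\star$. We therefore aim to cover the whole basin. This is also what removes the logarithm. Every region our procedure visits contains the nonrandom set $K_f$, and there are essentially only a bounded number of convex sets that contain $K_f$ and have comparable volume.

The spoilers in this problem are narrow wells. If $f$ has a unique minimizer, then $f-s\{1-(f-M(f))/\eta\}_+$ has convex sublevel sets and minimum $M(f)-s$, and it tends to $f$ in $L^2$ as $\eta\to0$. So an interval that is honest over all functions with convex sublevel sets has infinite expected length at $f$. Convexity excludes such wells (Lemma 3.3(a)), and this lets us pass from the surrogate back to $f$.

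### 1.3. Summary of Results

Section 2 shows that no honest region can be much smaller than $K_f$, and no honest interval much shorter than $t_f$.

Section 3 gives the procedure. It tests whether $f$ is constant on the current region and, if not, discards a fixed fraction of the region. Theorem 3.5 shows that the output covers $K_f$ and lies in a bounded dilate of it. Hence all the targets in (2) are attained at once, with constants free of $f$, $\Omega$, $\varepsilon$, $\alpha$ and the seminorm. The same procedure gives locally minimax point estimators. It also yields the uncertainty principle
$$
V^*(f)\,L^*(f)^2\asymp\varepsilon^2\log(1/\alpha)\qquad\text{for every } f\in\mathcal F .
$$

Theorems 3.7 and 3.8 treat regression with an unknown design density. Proofs are in Section 4.

### 1.4. Related Work

Benchmarks attached to a single function were developed by Cai, Low and Xia (2013) and Cai and Low (2015) for the value of a univariate function at a point. The closest work is Cai, Chen and Zhu (2024). The use of the flattened function $\max\{f,c\}$ to describe the benchmarks is theirs, as are the univariate uncertainty principle and the plan of localizing and then stopping. Chen (2022) treats additive convex functions, whose structure separates the coordinates. We know of no earlier result of this kind for general convex functions when $d\ge2$.

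The bands of Dümbgen (2003) and Datta, Mukherjee and Sen (2024) can be inverted to give honest regions, but simultaneous coverage costs them a logarithmic factor.

Shrinking a convex set by using function values goes back to Nemirovski and Yudin (1983); see Agarwal et al. (2013) for noisy values. Those methods choose where to sample and have worst-case guarantees. We reuse one passive data set.

Balancing the number of test sets against their scale follows Dümbgen and Spokoiny (2001). The rounding in Lemma 3.1 is the size reduction step of Lenstra, Lenstra and Lovász (1982).

### 1.5. Notation

A convex body is a compact convex set with nonempty interior. We write $|A|$ for volume and $A-A=\{x-y:x,y\in A\}$. Throughout, $0<\alpha\le1/5$, so that $z_\alpha^2\asymp\log(1/\alpha)$. Unless stated otherwise, $c$, $C$ and the constants in $\asymp$ depend only on $d$. We abbreviate $M=M(f)$ and let $x_0$ be any minimizer of $f$.

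Convexity gives, for $s\ge1$ and $t>0$,
$$
K_f(st)\subset x_0+s\,(K_f(t)-x_0),\qquad |K_f(st)|\le s^d|K_f(t)|. \tag{4}
$$
In particular $|K_f(t)|$ is continuous for $t>0$, so (3) has exactly one solution.

## 2. Limits on Adaptation

For point estimation we use the two-point benchmarks of Cai, Chen and Zhu (2024). When $f$ has a unique minimizer, let
$$
R_Z(f)=\sup_g\inf_{\hat x}\max_{h\in\{f,g\}}\mathsf E_h\|\hat x-Z(h)\|,\qquad
R_M(f)=\sup_g\inf_{\hat M}\max_{h\in\{f,g\}}\mathsf E_h|\hat M-M(h)|,
$$
where $g$ ranges over members of $\mathcal F$ with a unique minimizer.

**Theorem 2.1 (Lower Bounds).** *Fix $f\in\mathcal F$ and a seminorm.*

*(a) If $B$ and $I$ are honest, then each of the events*
$$
|B|\ge|K_f|/4,\qquad \operatorname{diam}(B)\ge\operatorname{diam}(K_f)/2,\qquad |I|\ge t_f
$$
*has $\mathsf P_f$-probability at least $3/10$.*

*(b) If $f$ has a unique minimizer and $\alpha=1/5$ in (3), then $R_Z(f)\ge\operatorname{diam}(K_f)/8$ and $R_M(f)\ge t_f/4$.*

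## 3. Adaptive Regions

### 3.1. Preliminaries

We need grids that fit convex bodies of any shape. Let $\mathcal G$ be the set of matrices $NH$, where $N$ is a lower triangular integer matrix with unit diagonal and $H$ is diagonal with entries in $\{2^k:k\in\mathbb Z\}$.

**Lemma 3.1.** *There is $\rho=\rho(d)$ such that, for every convex body $P$ and every $R>0$, some $G\in\mathcal G$ makes $GP$ contain a ball of radius $R$ and lie in a ball of radius $\rho R$.*

Fix one such $G=G(P)$ for each $P$. The *cells* of $P$ are the sets $G^{-1}(k+[0,1]^d)$, $k\in\mathbb Z^d$, that lie inside $P$.

**Lemma 3.2.** *One can choose $R$ and $r$, depending only on $d$, so that the following hold for every convex body $P$ and every compact convex $A\subset P$, in the coordinates $x\mapsto G(P)x$.*

*(a) The number of cells of $P$ contained in $A$, and the number meeting $A$, are each within $|P|/100$ of $|A|$.*

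*(b) $|A+[-r-1,r+1]^d|\le|A|+|P|/100$.*

*(c) If $|A|\ge|P|/5$, each point of $A$ lies in $Q+[-r,r]^d$ for some cell $Q\subset A$.*

*(d) If $|A|>0$, then $P-P\subset r\,(|P|/|A|)\,(A-A)$.*

These values of $R$ and $r$ are fixed from now on.

A *stage* on a convex body $P\subset\Omega$ is the following calculation. For each of the $q$ cells of $P$, compute the mean $y_Q=Y(Q)/|Q|$. Let $a$ and $b$ be the $\lceil q/4\rceil$th and $\lceil q/2\rceil$th smallest means, and put $D=b-a$. Call a cell *low* if $y_Q\le(a+b)/2$, and define
$$
P'=P\cap\Bigl(\operatorname{conv}\{\text{low cells}\}+G(P)^{-1}[-r,r]^d\Bigr).
$$
The spread $D$ is our statistic for testing that $f$ is constant on $P$. The stage is *$\delta$-accurate* if every cell satisfies
$$
\min_Qf-\delta\le y_Q\le\max_Qf+\delta .
$$

**Lemma 3.3.** *Suppose that $P$ contains a minimizer of $f$ and that the stage on $P$ is $\delta$-accurate. Put $h=b+\delta-M$.*

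*(a) We have $M\le a+\delta$, $\;h\le3d(D+2\delta)$ and $|P\cap K_f(h)|\ge0.48|P|$.*

*(b) If $t>0$ and $D>4\delta+2t$, then $P'\supset P\cap K_f(t)$ and $|P'|\le0.52|P|$.*

The last lemma limits the number of comparisons.

**Lemma 3.4.** *Fix a convex body $K$ and an integer $k\ge0$. Let $\mathcal Q_k$ consist of the cells of all convex bodies $P\supset K$ with $2^k\le|P|/|K|<2^{k+1}$. Then $\mathcal Q_k$ has at most $C2^{Ck}$ members, each of volume at least $c2^k|K|$.*

### 3.2. White Noise

Let $C_1=C_1(d)$ be the constant given in (8) below. Start from $P_0=\Omega$ and $J_{-1}=\mathbb R$. For $j=0,1,\dots$ do the following.

1. Run a stage on $P_j$, obtaining $a_j$, $D_j$ and $P_j'$. Put
$$
\Delta_j=\frac{C_1u}{\sqrt{|P_j|}},\qquad e_j=\max(D_j,\Delta_j),\qquad I_j=[a_j-5d\,e_j,\ a_j+e_j].
$$
2. Let $J_j$ be the image of $I_j$ under the nearest-point map onto $J_{j-1}$. This is $I_j\cap J_{j-1}$ whenever that intersection is nonempty.
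3. If $\min_{i\le j}D_i\le\Delta_j$ or $|P_j'|>\frac23|P_j|$, stop and report $\hat B=P_j$ and $\hat I=J_j$. Otherwise set $P_{j+1}=P_j'$.

The procedure always stops, because $\Delta_j$ grows geometrically. Each stage uses a bounded number of linear functionals of the data.

**Theorem 3.5 (Achievability).** *For every $f\in\mathcal F$,*
$$
\mathsf P_f\bigl\{K_f\subset\hat B\ \text{ and }\ [M,M+t_f]\subset\hat I\bigr\}\ge1-\alpha. \tag{5}
$$
*Moreover, there is a random variable $T$ with $\mathsf P_f\{T>Cs\}\le\alpha^{s^2}$ for all $s\ge1$, such that*
$$
\hat B\subset x_0+T(K_f-K_f),\qquad|\hat B|\le T^d|K_f|,\qquad\hat I\subset[M-Tt_f,\ M+Tt_f]. \tag{6}
$$

By (5), the procedure covers the minimizers and the minimum of both $f$ and $f^\star$. In particular it is honest. Every moment of $T$ is bounded, so Theorems 2.1 and 3.5 give our main conclusion.

**Corollary 3.6 (Optimality).** *For every $f\in\mathcal F$ and every seminorm,*
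$$
\begin{aligned}
\mathsf E_f|\hat B|&\asymp V^*(f)\asymp|K_f|,\\
\mathsf E_f\operatorname{diam}(\hat B)&\asymp W^*(f)\asymp\operatorname{diam}(K_f),\\
\mathsf E_f|\hat I|&\asymp L^*(f)\asymp t_f .
\end{aligned}
$$
*Hence $V^*(f)L^*(f)^2\asymp\varepsilon^2z_\alpha^2$. If $\alpha=1/5$ and $f$ has a unique minimizer, the centroid of $\hat B$ and the midpoint of $\hat I$ have risks at most $CR_Z(f)$ and $CR_M(f)$.*

**Example.** Let $f(x)=\sum_i|\langle v_i,x-x_0\rangle|^{p_i}$, where $x_0$ is interior, the $v_i$ are orthonormal and $p_i\ge1$. Put $\nu=\sum_i1/p_i$. For fixed $f$ and $\alpha$, as $\varepsilon\to0$, the interval has length of order $\varepsilon^{2/(2+\nu)}$. The region has width of order $\varepsilon^{2/(p_i(2+\nu))}$ in direction $v_i$. Neither the directions nor the exponents need be known.

**Remark.** When $d\ge2$, volume cannot be replaced by diameter in the uncertainty principle. For $f(x)=s|x_1|$ on $[-1,1]^2$ and large $s$, the basin has diameter at least 2 while $t_f=(su^2/4)^{1/3}$ is unbounded in $s$. So the minimizer and the minimum can both be hard, which cannot happen on the line.

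### 3.3. Random Design

Now let $|\Omega|=1$ and suppose that
$$
Y_i=f(X_i)+\sigma\xi_i,\qquad i=1,\dots,n.
$$
The $\xi_i$ are independent standard Normals. The $X_i$ are drawn independently, and independently of the noise, from an unknown density with values in $[1/\kappa,\kappa]$. We take $\sigma$ and $\kappa$ as known, and constants may now depend on $\kappa$.

A very small basin may contain no design points, however deep it is. Accordingly, for $m>1$ we replace (3) by
$$
\tau_f(m)=\min\bigl\{t>0:\ m\min(t,\sigma)^2\,|K_f(t)|\ge\sigma^2\bigr\}.
$$

#### 3.3.1. Lower Bounds

**Theorem 3.7.** *Theorem 2.1(a) holds in this model with $t_f$ replaced by $t=\tau_f(36\kappa n)$ and $K_f$ by $K_f(t)$.*

#### 3.3.2. Achievability

Let $y_Q$ be the average of the $Y_i$ with $X_i\in Q$, or zero if there are none. For a large constant $C_2$, put $m=n/(C_2z_\alpha)^2$ and $u=\sigma/\sqrt m$. Run the procedure of Section 3.2 with one extra rule: before stage $j$, stop and report $(P_j,J_{j-1})$ if $|P_j|<\beta_0/m$, where $\beta_0$ is given in (8). There are $O(\log n)$ stages, and each needs one pass through the data.

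**Theorem 3.8.** *This procedure is honest for every $n$. Suppose that $n>Cz_\alpha^2$, and put $t'=\tau_f(n/(Cz_\alpha^2))$ and $K'=K_f(t')$. Then, with probability at least $1-\alpha$,*
$$
\hat B\subset x_0+C(K'-K'),\qquad|\hat B|\le C|K'|,\qquad|\hat I|\le Ct'.
$$

**Corollary 3.9.** *Fix $\alpha$, and let constants depend on it. At every $f\in\mathcal F$, these bounds on the volume and on every diameter of $\hat B$ match Theorem 3.7 up to a constant factor. The bound on $|\hat I|$ matches Theorem 3.7 applied to a constant fraction of the sample. It matches at the full sample size whenever $\tau_f(36\kappa n)\le c\sigma$.*

## 4. Proofs

**Proof of Theorem 2.1.** For $x\in K_f$ and $\eta>0$, let $g=f^\star+\eta\|\cdot-x\|_2^2$. This function is convex, with unique minimizer $x$ and minimum $M+t_f$. Also $\limsup_{\eta\to0}\|g-f\|_2\le\varepsilon z_\alpha$.

By the Neyman–Pearson lemma, an event with $\mathsf P_g$-probability at most $\alpha$ has $\mathsf P_f$-probability at most $\Phi(\|g-f\|_2/\varepsilon-z_\alpha)$. Letting $\eta\to0$ gives
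$$
\mathsf P_f\{x\in B\}\ge\tfrac12\quad(x\in K_f),\qquad\mathsf P_f\{M+t_f\in I\}\ge\tfrac12. \tag{7}
$$
The same argument with $f+\eta\|\cdot-x_0\|_2^2$ gives $\mathsf P_f\{x_0\in B\}\ge1-\alpha$ and $\mathsf P_f\{M\in I\}\ge1-\alpha$.

Choose $x\in K_f$ with $\|x-x_0\|\ge\operatorname{diam}(K_f)/2$. Then $B$ contains both $x$ and $x_0$ with probability at least $1/2-\alpha\ge3/10$. Likewise $I$ contains both $M$ and $M+t_f$ with probability at least $3/10$.

For the volume, integrate (7) over $x$, as in Pratt (1961). The ratio $|B\cap K_f|/|K_f|$ lies in $[0,1]$ and has mean at least $1/2$. It is therefore at least $1/4$ with probability at least $1/3$. This proves (a).

For (b), take the same $x$. Since $2\Phi(z_{1/5}/2)-1<1/2$, the total variation distance between $\mathsf P_f$ and $\mathsf P_g$ is below $1/2$ for small $\eta$. By the triangle inequality, the two risks of any $\hat x$ then sum to at least $\|x-x_0\|/2$. The two risks of any $\hat M$ sum to at least $t_f/2$. $\square$

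**Proof of Lemma 3.1.** By the theorem of John (1948), some linear image $LP$ contains a ball of radius 1 and lies in a ball of radius $d$. After an orthogonal transformation, we may take $L$ lower triangular with positive diagonal.

Choose $H$ so that the diagonal of $HL^{-1}$ lies in $[1,2)$. In each row, working from right to left, subtract integer multiples of earlier rows until every entry below the diagonal lies in $[-1,1]$. The result is a matrix $U=NHL^{-1}$ with $\|U\|,\|U^{-1}\|\le C$.

Thus $NHP=U(LP)$ contains a ball, and lies in a ball, whose radii have ratio at most $C$. Multiplying $H$ by a power of two puts the inner radius in $[R,2R)$. $\square$

**Proof of Lemma 3.2.** The set $A$ lies in a ball of radius $\rho R$. For $s\le R$, the points within distance $s$ of $\partial A$ have volume at most
$$
CsR^{d-1}\le C'(s/R)|P|,
$$
where $C'\ge1$ does not depend on $R$. For points outside $A$ this follows from Steiner's formula and the monotonicity of intrinsic volumes. The points inside $A$ have volume at most $s$ times the surface area of $A$. See Schneider (2014) for these facts.

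Taking $s=R|A|/(2C'|P|)$ shows that $A$ contains a ball of this radius. Put $r=20C'\rho\sqrt d$. Then (d) follows by comparing balls.

If $|A|\ge|P|/5$, then $A$ contains a ball of radius $R/(10C')$. Shrink it toward a given $x\in A$ until its radius is $\sqrt d$, which is possible when $R$ is large. The new ball lies in $A$, and its center is within distance $r$ of $x$. The cell containing that center lies in the ball. This proves (c).

Finally, take $R$ so large that $C'(r+1)\sqrt d/R\le1/100$. The volume bound with $s=(r+1)\sqrt d$ gives (b). It also gives (a), because a cell that meets $A$ without lying in $A$ is within distance $\sqrt d$ of $\partial A$. $\square$

**Proof of Lemma 3.3.** Work in the coordinates of Lemma 3.2, so that $0.99|P|\le q\le|P|$. Let $F(s)=\{x\in P:f(x)\le s\}$. A cell with $y_Q\le s$ meets $F(s+\delta)$, and a cell inside $F(s)$ has $y_Q\le s+\delta$. Lemma 3.2(a) therefore gives
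$$
|F(a+\delta)|\ge0.23|P|,\qquad|F(b+\delta)|\ge0.48|P|,
$$
$$
|F(s)|\le0.26|P|\ \text{ if } s<a-\delta,\qquad|F(s)|\le0.51|P|\ \text{ if } s<b-\delta.
$$
The first line proves the first and third claims in (a).

For the second claim, put $\lambda=1-1/(3d)$, so that $\lambda^d\ge2/3$. Shrink $F(M+h)$ by the factor $\lambda$ toward a minimizer in $P$. By convexity the image lies in $F(M+\lambda h)$, so this set has volume at least $0.32|P|$. Hence $M+\lambda h\ge a-\delta$. Since $M+h=b+\delta$, this says that $h\le3d(D+2\delta)$.

For (b), put $\mu=(a+b)/2$. We have $\mu-\delta>a+\delta+t\ge M+t$. So $F(\mu-\delta)$ contains $P\cap K_f(t)$ and has volume at least $0.23|P|$. Every cell inside it is low, and Lemma 3.2(c) gives $F(\mu-\delta)\subset P'$.

On the other hand, every low cell meets the convex set $F(\mu+\delta)$. Hence
$$
P'\subset F(\mu+\delta)+[-r-1,r+1]^d.
$$
Since $\mu+\delta<b-\delta$, Lemma 3.2(b) gives $|P'|\le0.52|P|$. $\square$

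**Proof of Lemma 3.4.** A cell of $P$ has volume $|P|/|G(P)P|\ge c|P|$, which gives the volume bound.

Let $G_0=G(K)$, $G=G(P)=NH$ and $U=GG_0^{-1}$. The set $G_0K$ contains a ball of radius $R$, and its image $GK$ lies in a ball of radius $\rho R$. Thus $\|U\|\le\rho$. Also
$$
\det U=\frac{|GP|}{|G_0K|}\cdot\frac{|K|}{|P|}\ge\rho^{-d}2^{-k-1}.
$$
The diagonal entries of the triangular matrix $U$ are therefore powers of two in $[c2^{-k},\rho]$. They determine $H$, so there are at most $(C+k)^d$ choices of $H$.

Given $H$, each row of $U$ belongs to the lattice generated by the rows of $HG_0^{-1}$. This matrix is triangular with the same diagonal as $U$. Counting one coordinate at a time shows that the lattice has at most $(C2^k)^d$ points in $[-\rho,\rho]^d$. Hence there are at most $C2^{Ck}$ choices of $G$.

Finally, fix a point $x\in K$. For a given $G$, all the cells in question lie, in the coordinates of $G$, within distance $2\rho R$ of $Gx$. There are at most $C$ of them. $\square$

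**Proof of Theorem 3.5.** There are three parts.

*Part I: the noise.* Apply Lemma 3.4 with $K=K_f$, keeping only the cells inside $\Omega$. Define
$$
\Lambda=\frac1{t_f}\,\sup_{k\ge0}\,\max_{Q\in\mathcal Q_k}\frac{\varepsilon|W(Q)|}{|Q|}.
$$
For $Q\in\mathcal Q_k$, equation (3) shows that $\varepsilon W(Q)/|Q|$ has standard deviation at most $C2^{-k/2}t_f/z_\alpha$. Hence
$$
\mathsf P_f\{\Lambda>x\}\le\sum_{k\ge0}C2^{Ck}\exp(-c2^kx^2z_\alpha^2).
$$
For $x$ above a constant, the sum is at most $\exp(-cx^2z_\alpha^2/2)$. So there is $C_0\ge1$ with $\mathsf P_f\{\Lambda>C_0s\}\le\alpha^{s^2}$ for all $s\ge1$.

Every stage on a body containing $K_f$ is $\Lambda t_f$-accurate, however that body was selected. Set
$$
\gamma=3d(6C_0+2),\qquad\beta_0=3\gamma^d,\qquad C_1=(4C_0+2)\sqrt{\beta_0}. \tag{8}
$$

*Part II: coverage.* Suppose that $\Lambda\le C_0$, and put $\delta=C_0t_f$. Assume that $P_j\supset K_f$, which is true for $j=0$. We claim that
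$$
e_j>4\delta+2t_f. \tag{9}
$$
This is clear if $D_j>4\delta+2t_f$. Otherwise Lemma 3.3(a) gives $h\le\gamma t_f$, and (4) gives $0.48|P_j|\le\gamma^d|K_f|$. Thus
$$
D_j\le4\delta+2t_f\quad\Longrightarrow\quad|P_j|<\beta_0|K_f|. \tag{10}
$$
In that case $\Delta_j=C_1t_f\sqrt{|K_f|/|P_j|}>(4C_0+2)t_f$, which proves (9).

By (9) and Lemma 3.3(a),
$$
M\ge a_j-3d(D_j+2\delta)\ge a_j-5d\,e_j,\qquad M+t_f\le a_j+\delta+t_f\le a_j+e_j. \tag{11}
$$
So $[M,M+t_f]\subset I_j$.

If the procedure continues, then $D_j>\Delta_j$, and hence $D_j=e_j>4\delta+2t_f$. Lemma 3.3(b) then gives $P_{j+1}\supset K_f$. Induction on $j$ proves (5).

*Part III: size.* We now make no assumption on $\Lambda$. Put $S=\max(\Lambda,C_0)$, $t=t_f$, $K=K_f(t)$ and $\delta=St$. We use only two facts: whenever $P_j\supset K$, stage $j$ is $\delta$-accurate, and $\Delta_j\le C_1t$.

Call stage $j$ *steep* if $D_j>(4S+C_1)t$. Suppose that stages $0,\dots,j$ are steep and that $P_j\supset K$. Then $\min_{i\le j}D_i>\Delta_j$ and $D_j>4\delta+2t$. By Lemma 3.3(b), the procedure continues and $P_{j+1}\supset K$. As in (11), we also have $M\in I_j$.

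Volumes decrease geometrically during steep stages and cannot fall below $|K|$. So the procedure reaches a first stage $j$ that is not steep. At that stage,
$$
P_j\supset K,\qquad M\in J_{j-1},\qquad e_j\le CSt,\qquad h\le CSt.
$$

Since $M-\delta\le a_j\le M+h$, the interval $I_j$ lies within $CSt$ of $M$. The nearest-point map onto $J_{j-1}$ fixes $M$ and does not increase distances. So $J_j$, and hence its subset $\hat I$, also lies within $CSt$ of $M$.

Next, let $A=P_j\cap K_f(h)$. Lemma 3.3(a) gives $|A|\ge0.48|P_j|$, and (4) gives $A\subset x_0+CS(K-x_0)$. Therefore $|P_j|\le(CS)^d|K|$. By Lemma 3.2(d),
$$
P_j-P_j\subset3r(A-A)\subset CS(K-K).
$$
Since $x_0\in P_j$ and $\hat B\subset P_j$, we obtain (6) with $T=CS$. $\square$

**Proof of Theorem 3.7.** Let $t=\tau_f(36\kappa n)$ and $f^\star=\max\{f,M+t\}$, and let $w$ be the design density. For one observation, the Hellinger affinity between the laws under $f$ and $f^\star$ is
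$$
\int w\,e^{-(f-f^\star)^2/(8\sigma^2)}\ \ge\ 1-\frac{\kappa\,|K_f(t)|\min(t,\sigma)^2}{\sigma^2}\ =\ 1-\frac1{36n}.
$$
For $n$ observations the affinity is thus at least $35/36$. The total variation distance is then at most $\sqrt{2/36}<1/4$.

Adding $\eta\|\cdot-x\|_2^2$ to a regression function changes the law by an amount that vanishes as $\eta\to0$. Since $\alpha+1/4<1/2$, the bounds (7) hold. The rest of the proof of Theorem 2.1(a) is unchanged. $\square$

**Proof of Theorem 3.8.** If $m<\beta_0$, the procedure returns $(\Omega,\mathbb R)$, which is honest. Otherwise put $t_f=\tau_f(m)$ and $K_f=K_f(t_f)$. Then
$$
|K_f|\ge1/m,\qquad u/\sqrt{|K_f|}\le t_f .
$$
Equality holds in the first relation if $t_f>\sigma$, and in the second if $t_f\le\sigma$.

*Noise.* A cell in $\mathcal Q_k$ has expected count at least $c2^kn|K_f|\ge c2^kC_2^2z_\alpha^2$. The binomial Chernoff bound and Lemma 3.4 show that, for large $C_2$, every cell has at least half its expected count with probability at least $1-\alpha/2$.

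Condition on such a design. The average noise in a cell of $\mathcal Q_k$ is Normal with standard deviation at most $C2^{-k/2}t_f/z_\alpha$. The average of the values $f(X_i)$ in a cell lies between the extremes of $f$ on that cell. The calculation in Part I now gives a constant $C_0$ such that, with overall probability at least $1-\alpha$, every stage on a body containing $K_f$ is $C_0t_f$-accurate. Define the constants in (8) from this $C_0$, and work on this event.

*Coverage.* If $t_f\le\sigma$, Part II applies as written. If $t_f>\sigma$, every stage that is run has $|P_j|\ge\beta_0/m=\beta_0|K_f|$. Then (10) forces $D_j>4\delta+2t_f$, so (9) holds and the induction goes through.

*Size.* Suppose that $m>\beta_0$. Apply Part III with $S=C_0$ and $t=\tau_f(m/\beta_0)\ge t_f$. Its two facts hold because $K_f(t)\supset K_f$. The extra stopping rule is not triggered while $P_j\supset K_f(t)$, because $|K_f(t)|\ge\beta_0/m$. This proves the stated bounds. $\square$

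**Proof of Corollary 3.9.** Let $1<m_1<m_2$ and $t_i=\tau_f(m_i)$. Then $t_1\ge t_2$, and the definition of $\tau_f$ gives
$$
|K_f(t_1)|\le(m_2/m_1)\,|K_f(t_2)|.
$$
By Lemma 3.2(d), the diameters of the two sets differ by a factor of at most $rm_2/m_1$. If $t_2\le\sigma\sqrt{m_1/m_2}$, the definition also gives $t_1\le t_2\sqrt{m_2/m_1}$.

Take $m_1=n/(Cz_\alpha^2)$ and $m_2=36\kappa n$ to obtain the first and last claims. For the middle claim, apply Theorem 3.7 with sample size at most $m_1/(36\kappa)$. $\square$

## 5. Discussion

The difficulty of locating the minimum of a convex function is described by one convex set, the set of minimizers of its surrogate. The data determine this set up to a bounded dilation, in any dimension and whatever its shape.

Adding a known linear function preserves both the model and the class $\mathcal F$. The results therefore also give optimal inference for the convex conjugate of $f$, and its subdifferential, at any fixed point. They apply to the maximum of a concave function by a change of sign.

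Some questions remain. Our constants grow quickly with $d$, and we have neither tuned them for practice nor determined how much growth is necessary. In regression we assumed that $\sigma$ is known, and our size bounds there hold in probability rather than in expectation. Finally, we have not treated lattice designs. When $d\ge2$, a thin basin can pass between the rows of a lattice, so the benchmark for such designs need not be governed by volume.

## References

Agarwal, A., Foster, D. P., Hsu, D., Kakade, S. M. and Rakhlin, A. (2013). Stochastic convex optimization with bandit feedback. *SIAM Journal on Optimization*, 23, 213–240.

Cai, T. T., Chen, R. and Zhu, Y. (2024). Estimation and inference for minimizer and minimum of convex functions: optimality, adaptivity and uncertainty principles. *The Annals of Statistics*, 52. arXiv:2305.00164.

Cai, T. T. and Low, M. G. (2015). A framework for estimation of convex functions. *Statistica Sinica*, 25, 423–456.

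Cai, T. T., Low, M. G. and Xia, Y. (2013). Adaptive confidence intervals for regression functions under shape constraints. *The Annals of Statistics*, 41, 722–750.

Chen, R. (2022). *Estimation and Inference for Convex Functions and Computational Efficiency in High Dimensional Statistics.* Ph.D. thesis, University of Pennsylvania.

Datta, P., Mukherjee, S. and Sen, B. (2024). Optimal confidence bands for shape-restricted regression in multidimensions. arXiv:2401.12753.

Dümbgen, L. (2003). Optimal confidence bands for shape-restricted curves. *Bernoulli*, 9, 423–449.

Dümbgen, L. and Spokoiny, V. G. (2001). Multiscale testing of qualitative hypotheses. *The Annals of Statistics*, 29, 124–152.

Genovese, C. and Wasserman, L. (2008). Adaptive confidence bands. *The Annals of Statistics*, 36, 875–905.

John, F. (1948). Extremum problems with inequalities as subsidiary conditions. In *Studies and Essays Presented to R. Courant*, 187–204. Interscience, New York.

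Lenstra, A. K., Lenstra, H. W. and Lovász, L. (1982). Factoring polynomials with rational coefficients. *Mathematische Annalen*, 261, 515–534.

Nemirovski, A. S. and Yudin, D. B. (1983). *Problem Complexity and Method Efficiency in Optimization.* Wiley, New York.

Pratt, J. W. (1961). Length of confidence intervals. *Journal of the American Statistical Association*, 56, 549–567.

Schneider, R. (2014). *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed. Cambridge University Press, Cambridge.
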